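\documentclass[a4paper,12pt]{amsart}

\usepackage{enumerate,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\PP}{{\mathbb P}^1}
\DeclareMathOperator{\PSL}{PSL}

\numberwithin{equation}{section}

\begin{document}

\title[Minimal sets for horocycle flows]{Minimal sets for horocycle flows on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimal sets of horocycle flows on arbitrary hyperbolic surfaces are
determined up to time change. Apart from closed horocycles and the
non-wandering sets of convex cocompact surfaces, they are exactly the special
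flows over minimal homeomorphisms of the locally compact, non-compact Cantor
set. All of the latter occur on a single surface of the first kind, which may be
chosen to cover any given surface of finite area. As a consequence, every ergodic
transformation preserving a non-atomic, finite or infinite measure is a
cross-section of a minimal set with a unique, up to scaling, invariant Radon
measure.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper deals with the problem of describing the minimal sets of the horocycle
flow on a hyperbolic surface. G.~A.~Hedlund \cite{H1} proved that the flow is
minimal when the surface is compact. When the fundamental group is finitely
generated, a minimal set is either a single horocycle or the non-wandering set of
a convex cocompact surface; see P.~Eberlein \cite{E} and F.~Dal'Bo \cite{D2}.
Surfaces of infinite type behave differently. M.~Kulikov \cite{Ku} and
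S.~Matsumoto \cite{Mats} constructed such surfaces whose horocycle flows have no
minimal sets. Invariant measures have a parallel history. H.~Furstenberg
\cite{Fu} proved unique ergodicity in the compact case, and M.~Ratner \cite{R}
showed that on any surface a finite ergodic measure is either carried by a
periodic horocycle or proportional to the volume. For large classes of surfaces,
M.~Burger \cite{B}, O.~Sarig \cite{S} and O.~Landesberg and E.~Lindenstrauss
\cite{LL} showed that an ergodic Radon measure is either carried by one horocycle
or quasi-invariant under the geodesic flow. Only recently did F.~Dal'Bo, J.~Farre,
O.~Landesberg and Y.~Minsky \cite{DFLM} find the first minimal sets outside the
classical list, together with the first conservative invariant Radon measures
which are singular with respect to the geodesic flow.

The examples of \cite{DFLM} show that the classical list is incomplete. Our purpose
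is to complete it. Theorem~\ref{trichotomy} says that every minimal set outside
the list is a special flow over a locally compact Cantor minimal system.
Theorem~\ref{main}, the main result, says that there is no further restriction:
every locally compact Cantor minimal system occurs. Moreover, all of them occur on
one surface, which is of the first kind and covers a prescribed surface of finite
area. Combining this with the model theorems of R.~I.~Jewett \cite{J}, W.~Krieger
\cite{Kr} and H.~Yuasa \cite{Y}, we show in Corollary~\ref{measures} that every
ergodic transformation, for instance a Bernoulli shift, is a cross-section of a
minimal set with a unique invariant Radon measure on this surface. By Ratner's
theorem these measures are infinite, so one cannot hope to realize every ergodic
flow without changing time. We do not determine which roof functions occur, that
is, we do not classify the minimal sets up to conjugacy.

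The construction starts from Kakutani-Rohlin towers, whose use for locally compact
systems is due to A.~I.~Danilenko \cite{Da} and H.~Matui \cite{Matu}. We fix one
graph containing the Bratteli diagrams of all such towers and label its edges by
elements of a lattice, so that each column of a tower becomes a long arc of a
horocycle. The labels are supplied by mixing of the geodesic flow, as in the work
of J.~Kahn and V.~Markovic \cite{KM}. The crucial point is
Proposition~\ref{key}, which bounds from below the length wasted by a path that
goes down in the diagram. It implies that the horocycles have no accumulation
points other than the intended ones. The idea of controlling horocycle orbit
closures by the length which geodesic rays waste is that of J.~Farre, O.~Landesberg
and Y.~Minsky \cite{FLM}; see also \cite{DFLM}.

\section{Horocycles and cross-sections}\label{sec_necessary}

In this section, we fix notation and find the possible forms of a minimal set.
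Elements of $G=\PSL(2,\R)$ are written as matrices. Put
\[
a_t=\begin{pmatrix} \exp(t/2) & 0\\ 0 & \exp(-t/2)\end{pmatrix},\quad
u_s=\begin{pmatrix} 1 & s\\ 0 & 1\end{pmatrix},\quad
v_r=\begin{pmatrix} 1 & 0\\ r & 1\end{pmatrix}.
\]
By a {\em Fuchsian group} we mean a torsion-free discrete subgroup $\Gamma$ of $G$.
The unit tangent bundle of the hyperbolic surface $\Gamma\backslash{\mathbb H}^2$
is $\Gamma\backslash G$. The {\em horocycle flow} and the {\em geodesic flow} are
the right multiplications by $u_s$ and by $a_t$, respectively. A {\em minimal set}
is a nonempty closed set which is invariant under the horocycle flow and in which
every orbit is dense.

Let $\Omega=(\R^2\setminus\{0\})/\pm1$. We write column vectors as $(z_1,z_2)$, and
use the maximum norm and the associated operator norm. The line spanned by
$z\in\Omega$ is called its {\em direction}. It is a point of
$\PP=\partial{\mathbb H}^2$. Let $\varpi(g)\in\Omega$ denote the first column of
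$g\in G$. The fibers of $\varpi$ are the orbits of $\{u_s\}$. For
$z=\lambda(1,\rho)$ with $\lambda>0$, put
\[
F(z)=\begin{pmatrix}\lambda & 0\\ \lambda\rho & \lambda^{-1}\end{pmatrix}.
\]
The map $(z,s)\mapsto F(z)u_s$ is a homeomorphism onto an open subset of $G$. The
closed sets $M\subset\Gamma\backslash G$ invariant under the horocycle flow
correspond bijectively to the closed $\Gamma$-invariant subsets
\[
Y(M)=\{\varpi(g)\mid \Gamma g\in M\}
\]
of $\Omega$. Horocycle orbits correspond to $\Gamma$-orbits, and
$Y(Ma_t)=\exp(t/2)Y(M)$.

Let $\Lambda(\Gamma)\subset\PP$ be the limit set. The group, or the surface, is
{\em of the first kind} if $\Lambda(\Gamma)=\PP$. Let $\E_\Gamma$ be the closed
invariant set for which $Y(\E_\Gamma)$ consists of all vectors with directions in
$\Lambda(\Gamma)$. We use the following facts about a non-elementary Fuchsian group
$\Gamma$, for which \cite{D2} is a general reference.
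\begin{enumerate}[(a)]
\item\label{fact_limit}
The limit set is the smallest nonempty closed invariant subset of $\PP$. The pairs
of fixed points of hyperbolic elements are dense in $\Lambda(\Gamma)^2$.
\item\label{fact_length}
The translation lengths of hyperbolic elements generate a dense subgroup of $\R$
\cite{D1}.
\item\label{fact_minimal}
The set $\E_\Gamma$ is the non-wandering set of the horocycle flow. It is minimal
if and only if $\Gamma$ is convex cocompact, the cocompact case being included.
\end{enumerate}

\begin{definition}
A {\em locally compact Cantor minimal system} is a pair $(X,S)$, where $X$ is a
non-compact, locally compact, totally disconnected, separable metric space without
isolated points, and $S$ is a homeomorphism of $X$ all of whose orbits are dense.
A {\em roof function} is a continuous function $f:X\to(0,\infty)$ whose sum along
every forward orbit and every backward orbit diverges. The {\em special flow} under
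$f$ is the flow induced by translations of $\R$ on
\[
X_f=(X\times\R)/\bigl((x,s+f(x))\sim(Sx,s)\bigr).
\]
The class of $(x,s)$ is denoted by $[x,s]$.
\end{definition}

Any two special flows over $(X,S)$ are conjugate after a continuous time change.

\begin{lemma}\label{ordinary}
Let $\Gamma$ be a Fuchsian group and $J\subset\PP\setminus\Lambda(\Gamma)$ a compact
set. Then, there exists $c_J>0$ such that $\|gz\|\ge c_J\|g\|\,\|z\|$ for all
$g\in\Gamma$ and all $z$ with direction in $J$.
\end{lemma}

\begin{proof}
Otherwise, there are $g_n\in\Gamma$ and unit vectors $z_n$ with directions in $J$
such that $\|g_nz_n\|/\|g_n\|\to0$. Then $\|g_n\|\to\infty$. Along a subsequence,
$g_n/\|g_n\|$ converges to a matrix of rank one whose kernel belongs to $J$. This
kernel is the limit of the points $g_n^{-1}(\sqrt{-1})\in{\mathbb H}^2$, so it
belongs to $\Lambda(\Gamma)$. This is a contradiction.
\end{proof}

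The next two lemmas rest on classical arguments; compare \cite{D2,Mats}.

\begin{lemma}\label{dichotomy}
Let $M\subset\Gamma\backslash G$ be a minimal set which is not a single orbit. Then,
$\Gamma$ is non-elementary, $Y=Y(M)$ has no isolated points, and all directions of
$Y$ lie in $\Lambda(\Gamma)$. Moreover, either $M=\E_\Gamma$ or the sets $Ma_t$,
$t\in\R$, are pairwise disjoint.
\end{lemma}

\begin{proof}
No $\Gamma$-orbit in $Y$ is closed or relatively open, so $Y$ has no isolated
points. By Lemma~\ref{ordinary}, a vector with direction outside $\Lambda(\Gamma)$
has a closed orbit. Hence, the directions of $Y$ lie in $\Lambda(\Gamma)$. An
elementary Fuchsian group is trivial or cyclic, and acts by scalars on each line of
its limit set with closed orbits. Therefore, $\Gamma$ is non-elementary.

The set $H=\{\lambda>0\mid\lambda Y=Y\}$ is a closed subgroup of $(0,\infty)$. By
minimality, it contains every $\lambda$ for which $\lambda Y$ meets $Y$. If
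$H=\{1\}$, then the sets $Ma_t$ are pairwise disjoint. Suppose $H$ contains some
$\lambda>1$. Every direction of $Y$ is then represented in the compact set
$\{z\in Y\mid 1\le\|z\|\le\lambda\}$. Hence, the set of directions of $Y$ is closed,
and it equals $\Lambda(\Gamma)$ by (\ref{fact_limit}). In particular, $Y$ contains
an expanding eigenvector of every hyperbolic element. If the translation length of
the element is $l$, then $\exp(l/2)\in H$. It follows from (\ref{fact_length}) that
$H=(0,\infty)$, that is, $M=\E_\Gamma$.
\end{proof}

\begin{lemma}\label{noncompact}
In the second case of Lemma~\ref{dichotomy}, $Y$ is totally disconnected and $M$ is
not compact.
\end{lemma}

\begin{proof}
Distinct points of $Y$ have distinct directions, and no direction of $Y$ is fixed
by a hyperbolic element. A compact subset of $Y$ is thus homeomorphic to a compact
subset of $\Lambda(\Gamma)$ which, by (\ref{fact_limit}), contains no interval.
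Since $Y$ is locally compact, it is totally disconnected.

Fix $\Gamma g\in M$. Since $\varpi(g)$ is not isolated in $Y$, there exist
$\rho_n\to0$ and $\theta_n\to0$ with $\rho_n\ne0$ and
$\Gamma gv_{\rho_n}a_{\theta_n}\in M$. Observe that
\[
v_\rho u_{1/\rho}=u_{1/(2\rho)}\begin{pmatrix}1/2&0\\ \rho&2\end{pmatrix},
\]
and that $a_\theta$ normalizes $\{u_s\}$. Hence, $M$ contains both
\[
p_n:=\Gamma gu_{1/(2\rho_n)}\quad\textrm{and}\quad
p_n\begin{pmatrix}1/2&0\\ \rho_n&2\end{pmatrix}a_{\theta_n}.
\]
If $M$ were compact, an accumulation point $p$ of $\{p_n\}$ would satisfy $p\in M$
and $pa_{-\log4}\in M$, contrary to the assumption.
\end{proof}

\begin{theorem}\label{trichotomy}
Let $\Gamma$ be a Fuchsian group and $M\subset\Gamma\backslash G$ a minimal set.
Then, one of the following holds:
\begin{enumerate}
\item
$M$ is a single closed orbit, periodic or not;
\item
$\Gamma$ is non-elementary and convex cocompact, and $M=\E_\Gamma$;
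\item\label{third}
the horocycle flow on $M$ is topologically conjugate to a special flow over a
locally compact Cantor minimal system, and the sets $Ma_t$ are pairwise disjoint.
\end{enumerate}
\end{theorem}

\begin{proof}
In view of (\ref{fact_minimal}) and Lemma~\ref{dichotomy}, we may assume that
Lemma~\ref{noncompact} applies. It remains to construct a cross-section, which is
done as for general one-dimensional flows \cite{AM}. Call a Cantor set $T\subset M$
a {\em transversal} if, for some $0<\epsilon\le1$, the map $(p,s)\mapsto pu_s$ sends
$T\times(-\epsilon,\epsilon)$ homeomorphically onto an open subset of $M$, called a
{\em box} of $T$. Every point $\Gamma g\in M$ has arbitrarily small boxes around it:
take $T=\{\Gamma gF(z)\mid z\in C\}$, where $C$ is a small compact open neighborhood
of $(1,0)$ in $g^{-1}Y$.

Cover $M$ by a locally finite sequence of boxes, with transversals $T_1,T_2,\dots$.
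An orbit meets a transversal at a discrete set of times. Hence, we may partition
$T_i$ into finitely many clopen sets and move each of them slightly along the flow,
inside the box, so that the resulting transversal misses those already chosen. We
thus obtain a locally finite family of disjoint transversals. Their union $X$ is
closed, and it meets every orbit segment of length $4$. Since $M$ is not compact,
neither is $X$.

Let $f$ be the first return time to $X$, and $S$ the first return map. The function
$f$ is lower semicontinuous because $X$ is closed and locally a transversal. It is
upper semicontinuous because boxes are open. The same holds for the reversed flow,
so $S$ is a homeomorphism. The minimality of $M$ implies that of $S$. Finally,
$[x,s]\mapsto xu_s$ is a continuous, open bijection from $X_f$ onto $M$.
\end{proof}

\section{A universal diagram in a lattice}\label{sec_diagram}

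In this section, we construct a subgroup $\Gamma$ of a given torsion-free lattice
$\Gamma_0\subset G$, and associate vectors with paths in a graph. We start from the
formula
\begin{equation}\label{bruhat}
v_ra_\tau u_{-\sigma}=\exp(\tau/2)
\begin{pmatrix}1&-\sigma\\ r&-r\sigma+\exp(-\tau)\end{pmatrix}.
\end{equation}
Every element of $G$ with a nonzero upper left entry has this form.

\begin{lemma}\label{connection}
Let $I,J\subset\R$ be nonempty open intervals and let $\delta>0$. Then, for every
sufficiently large $t$, the lattice $\Gamma_0$ contains an element
$v_ra_\tau u_{-\sigma}$ with $r\in I$, $\sigma\in J$ and $|\tau-t|<\delta$.
\end{lemma}

\begin{proof}
Fix $r_0\in I$, $\sigma_0\in J$ and a symmetric neighborhood $W$ of the identity.
The geodesic flow on $\Gamma_0\backslash G$ is mixing \cite{H2}. Hence,
$\Gamma_0v_{r_0}Wa_t$ meets $\Gamma_0u_{\sigma_0}W$ for all large $t$. This gives an
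element $\gamma=v_{r_0}wa_tw'u_{-\sigma_0}\in\Gamma_0$ with $w,w'\in W$. If $W$ is
small and $t$ is large, then $\pm\exp(-t/2)\gamma$ is as close as we please to
\[
\begin{pmatrix}1&-\sigma_0\\ r_0&-r_0\sigma_0\end{pmatrix}.
\]
Now compare with \eqref{bruhat}.
\end{proof}

Assign to each $j\in\N=\{1,2,\dots\}$ a finite, possibly empty, word $c(j)$ over
$\{1,\dots,j-1\}$, in such a way that every finite word over $\N$ equals $c(j)$ for
infinitely many $j$. Define a graph $\D$ with vertex set $\N$ as follows. If
$c(j)=c_1c_2\cdots c_k$, then draw edges $e_1,\dots,e_k$, where $e_i$ has
{\em lower end} $e_i^-=c_i$ and {\em upper end} $e_i^+=j$. These edges are ordered
by $e_1<\dots<e_k$. The graph is connected, since any two vertices occur together
in some word. Each vertex is the upper end of finitely many edges and the lower end
of infinitely many.

\begin{lemma}\label{labels}
There exist numbers $t_j$, with $t_1=1$ and $t_{j+1}\ge10t_j$, and elements
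$g_e=v_{r_e}a_{\tau_e}u_{-\sigma_e}\in\Gamma_0$, one for each edge $e$, which have
the following properties, where $\kappa_e=\exp(-\tau_e/4)$.
\begin{enumerate}
\item\label{sizes}
If $e^+=j$, then $0<r_e\le10^{-j}$, $0<\sigma_e\le1/2$, $\kappa_e\le10^{-j}$ and
\[
|\tau_e-(t_j-t_{e^-})|\le10^{-j}.
\]
\item\label{sep_r}
If distinct edges $e,e'$ have the same lower end, then
\[
|r_e-r_{e'}|\ge4\max\{\kappa_e,\kappa_{e'}\}.
\]
\item\label{sep_sigma}
If edges $e<e'$ have the same upper end, then
\[
\sigma_{e'}-\sigma_e\ge4\max\{\kappa_e,\kappa_{e'}\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by induction on $j$. If $c(j)$ is empty and $j\ge2$, put
$t_j=10t_{j-1}$. Otherwise, let $e_1<\dots<e_k$ be the edges with upper end $j$, and
put $J_i=(\frac{2i-1}{4k},\frac{2i}{4k})$. If $t_j$ is large enough, then
Lemma~\ref{connection} provides elements $g_{e_i}$ with
\[
\sigma_{e_i}\in J_i,\qquad r_{e_i}\in10^{-j}(\tfrac12+J_i),\qquad
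|\tau_{e_i}-(t_j-t_{e_i^-})|\le10^{-j},
\]
and with $\kappa_{e_i}\le10^{-j}/(16k)$. Property~\eqref{sizes} is clear. The
intervals $J_i$ are separated by gaps of length $1/(4k)$. This gives
\eqref{sep_sigma}, and also \eqref{sep_r} for edges with a common upper end. If
$e^+=j<e'^+$, then $r_e-r_{e'}\ge\frac25\cdot10^{-j}$, while $\kappa_e$ and
$\kappa_{e'}$ are at most $10^{-j}/16$. This gives \eqref{sep_r} in the remaining
case.
\end{proof}

We fix these data. An upper end is always at least $2$. Since
$\tau_e\le t_{e^+}$, we have
\begin{equation}\label{kappa}
\kappa_e\ge\exp(-t_{e^+}/4).
\end{equation}

A {\em step} $\alpha$ is an edge $e$ traversed either {\em upward}, from $e^-$ to
$e^+$, or {\em downward}. We put $g_\alpha=g_e$ in the former case and
$g_\alpha=g_e^{-1}$ in the latter. The symbols $r_\alpha$, $\sigma_\alpha$,
$\tau_\alpha$, $\kappa_\alpha$ and $\alpha^\pm$ always refer to the underlying edge.
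A path is {\em reduced} if no step is followed immediately by its reverse. For a
finite path $P=\alpha_1\cdots\alpha_n$, put $g_P=g_{\alpha_1}\cdots g_{\alpha_n}$.
Define
\[
\Gamma=\{g_P\mid P\textrm{ is a closed path based at the vertex }1\}.
\]
This is a subgroup of $\Gamma_0$, and hence a Fuchsian group.

With a step $\alpha$, we associate a cone $C_\alpha\subset\Omega$ by
\[
C_\alpha=
\begin{cases}
\{\lambda(1,r_\alpha+\eta)\mid\lambda>0,\ |\eta|\le\kappa_\alpha\}
&\textrm{if $\alpha$ is upward},\\
\{\lambda(\sigma_\alpha+\eta,1)\mid\lambda>0,\ |\eta|\le\kappa_\alpha\}
&\textrm{if $\alpha$ is downward}.
\end{cases}
\]
In both cases, $\lambda$ is the norm of the vector. By Lemma~\ref{labels}, the cones
of distinct steps starting at the same vertex are disjoint.

\begin{lemma}\label{cones}
Let $\alpha\beta$ be a reduced path and let $z\in C_\beta$. Then,
$g_\alpha z\in C_\alpha$ and
\[
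\|g_\alpha z\|=\mu\exp(\tau_\alpha/2)\|z\|
\]
with $\mu\ge\kappa_\alpha$. If both steps are upward, then
$|\mu-1|\le10^{-\alpha^+-1}$.
\end{lemma}

\begin{proof}
By \eqref{bruhat},
\[
g_\alpha z=\exp(\tau_\alpha/2)\bigl(\langle q,z\rangle p+\kappa_\alpha^4Ez\bigr).
\]
If $\alpha$ is upward, then $p=(1,r_\alpha)$, $q=(1,-\sigma_\alpha)$ and
$E(z_1,z_2)=(0,z_2)$. If $\alpha$ is downward, then $p=(\sigma_\alpha,1)$,
$q=(-r_\alpha,1)$ and $E(z_1,z_2)=(z_1,0)$. Assume $\|z\|=1$ and put
$\mu=|\langle q,z\rangle|$. For some $\eta$ with $|\eta|\le\kappa_\beta$,
\[
\mu=
\begin{cases}
|1-\sigma_\alpha(r_\beta+\eta)|&\textrm{if both steps are upward},\\
|1-r_\alpha(\sigma_\beta+\eta)|&\textrm{if both steps are downward},\\
|\sigma_\beta+\eta-\sigma_\alpha|&\textrm{if only $\alpha$ is upward},\\
|r_\beta+\eta-r_\alpha|&\textrm{if only $\beta$ is upward}.
\end{cases}
\]
In the first case $|\mu-1|\le10^{-\beta^+}\le10^{-\alpha^+-1}$, and in the second
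$\mu\ge0.99$. In the last two cases the underlying edges are distinct, so
$\mu\ge3\kappa_\alpha$ by Lemma~\ref{labels}. Thus, $\mu\ge\kappa_\alpha$ in every
case, and $\kappa_\alpha^4\|Ez\|/\mu\le\kappa_\alpha$. The assertions follow.
\end{proof}

A {\em ray} is an infinite path $x=e_1e_2\cdots$ consisting of upward steps. We
write $x^{(n)}=e_{n+1}e_{n+2}\cdots$, and call $x^{(n)}$ a {\em tail} of $x$. The set
of rays carries the product topology.

\begin{lemma}\label{rays}
There is a continuous map $x\mapsto\xi(x)=\lambda(x)(1,\rho(x))$ on the set of rays
such that, for every ray $x=e_1e_2\cdots$ starting at $j$,
\[
\xi(x)\in C_{e_1},\qquad \xi(x)=g_{e_1}\xi(x^{(1)}),\qquad
|\log\lambda(x)+t_j/2|\le0.1.
\]
\end{lemma}

\begin{proof}
By \eqref{bruhat},
\[
g_e(1,\rho)=\exp(\tau_e/2)(1-\sigma_e\rho)\,(1,\phi_e(\rho)),\qquad
\phi_e(\rho)=r_e+\frac{\kappa_e^4\rho}{1-\sigma_e\rho}.
\]
The map $\phi_e$ sends $[-1,1]$ into $[r_e-\kappa_e,r_e+\kappa_e]$, and its
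derivative there is at most $1/2$. Hence,
$\rho(x)=\lim_n\phi_{e_1}\circ\dots\circ\phi_{e_n}(0)$ exists and is continuous. Put
\[
\lambda(x)=\exp(-t_j/2)\prod_{n=1}^\infty
\exp\Bigl(\frac{\tau_{e_n}-t_{e_n^+}+t_{e_n^-}}2\Bigr)
\bigl(1-\sigma_{e_n}\rho(x^{(n)})\bigr).
\]
The logarithm of the $n$-th factor has absolute value at most $10^{-e_n^+}$, and
$2\le e_1^+<e_2^+<\cdots$. The product therefore converges uniformly and satisfies
the stated bound. The relation $\xi(x)=g_{e_1}\xi(x^{(1)})$ follows from the
definitions.
\end{proof}

An infinite path is {\em admissible} if it is reduced and has only finitely many
downward steps. An admissible path is written uniquely as $\omega=Px$, where $x$ is
a ray and $P$ is either empty or ends with a downward step. We call $P$ the
{\em head} of $\omega$, and put $\xi(\omega)=g_P\xi(x)$. If $Q$ is any finite path
ending where a ray $y$ starts, then cancelling the backtracks of $Qy$ gives an
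admissible path $\omega$ which shares a tail with $y$. By Lemma~\ref{rays},
$\xi(\omega)=g_Q\xi(y)$.

\begin{proposition}\label{key}
The admissible paths starting at the vertex $1$ have the following properties.
\begin{enumerate}
\item\label{key_injective}
If $\omega\ne\omega'$, then $\xi(\omega)$ and $\xi(\omega')$ have distinct
directions.
\item\label{key_proper}
We have $\|\xi(\omega)\|\ge1/2$ for every $\omega$. For each $R>0$, the paths
$\omega$ with $\|\xi(\omega)\|\le R$ have only finitely many different heads.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{cones} and \ref{rays}, the vector of any admissible path lies in the
cone of its first step. If we delete the longest common initial part of $\omega$
and $\omega'$, then the vectors of the remaining paths lie in disjoint cones. This
proves \eqref{key_injective}.

For an admissible path $\omega$ starting at any vertex $i$, put
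$N(\omega)=\log\|\xi(\omega)\|+t_i/2$. Lemma~\ref{rays} says that $N\ge-0.1$ on
rays. Suppose $\alpha\omega$ is admissible, and put $j=\alpha^+$. By
Lemma~\ref{cones},
\[
N(\alpha\omega)-N(\omega)=\log\mu+\tfrac12\bigl(\tau_\alpha\mp(t_j-t_{\alpha^-})\bigr),
\]
where the upper sign is taken if $\alpha$ is upward. We have $t_j\ge10$,
$t_{\alpha^-}\le t_j/10$ and, by \eqref{kappa}, $\log\mu\ge-t_j/4$. Therefore, the
increment is at least
\[
\begin{cases}
0.6\,t_j&\textrm{if $\alpha$ is downward},\\
-t_j/4-10^{-j}&\textrm{if $\alpha$ is upward and the next step is downward},\\
-10^{-j}&\textrm{if $\alpha$ and the next step are upward}.
\end{cases}
\]
The upper ends in a run of consecutive upward steps are distinct. Hence, a maximal
such run in the head, ending at a vertex $j$, contributes at least $-t_j/4-0.1$. It
is followed by a downward step with upper end $j$, and
$0.6\,t_j-t_j/4-0.1\ge t_j/4$. Summing up, we obtain
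\begin{equation}\label{slack}
N(\omega)\ge-0.1+\frac14\sum_{\alpha}t_{\alpha^+},
\end{equation}
where $\alpha$ runs over the downward steps of $\omega$, counted with multiplicity.

Now let $\omega$ start at $1$. Then \eqref{slack} gives
$\|\xi(\omega)\|\ge\exp(-0.6)>1/2$. If $\|\xi(\omega)\|\le R$, then it bounds both the
number of downward steps and their upper ends in terms of $R$. Each upward run in
the head ends at one of these upper ends. So the length of the head and all of its
vertices are bounded. Only finitely many edges have their upper ends below a given
bound, and \eqref{key_proper} follows.
\end{proof}

\section{Realization of minimal systems}\label{sec_realization}

In this section, we first realize all locally compact Cantor minimal systems in
$\Gamma\backslash G$, where $\Gamma$ is the group of Section~\ref{sec_diagram}. We
then enlarge $\Gamma$ to a group of the first kind.

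If $P$ is a path from $1$ to $j$, then the coset $\Gamma g_P$ depends only on $j$.
Hence, for a ray $x$ starting at $j$, we may define
\[
\Psi(x)=\Gamma g_PF(\xi(x))\in\Gamma\backslash G.
\]
The map $\Psi$ is continuous.

\begin{lemma}\label{displacement}
Let $y$ be a ray starting at $j$, and let $e$ be an edge with $e^+=j$. Then,
$\Psi(ey)=\Psi(y)u_{d(ey)}$, where
\[
d(ey)=\frac{\sigma_e}{\lambda(y)^2(1-\sigma_e\rho(y))}.
\]
We have $0\le d(ey)\le2\exp(t_j)$. If $e'>e$ is another edge with upper end $j$,
then $d(e'y)-d(ey)\ge\exp(3t_j/4)$.
\end{lemma}

\begin{proof}
The matrices $g_eF(\xi(y))$ and $F(\xi(ey))$ have the same first column, so
$g_eF(\xi(y))=F(\xi(ey))u_s$ for some $s$. Comparing their upper right entries gives
\[
-\exp(\tau_e/2)\sigma_e\lambda(y)^{-1}=\lambda(ey)s
=\exp(\tau_e/2)(1-\sigma_e\rho(y))\lambda(y)s.
\]
Thus, $s=-d(ey)$, which proves the first assertion. By Lemma~\ref{rays},
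$\lambda(y)^{-2}$ lies between $\frac12\exp(t_j)$ and $2\exp(t_j)$, and
$|\rho(y)|\le1/50$. This gives the bounds for $d(ey)$. Finally,
\[
d(e'y)-d(ey)=\frac{\sigma_{e'}-\sigma_e}
{\lambda(y)^2(1-\sigma_e\rho(y))(1-\sigma_{e'}\rho(y))},
\]
and the numerator is at least $4\exp(-t_j/4)$ by Lemma~\ref{labels} and
\eqref{kappa}.
\end{proof}

\begin{proposition}\label{realization}
Let $(X,S)$ be a locally compact Cantor minimal system. Then, there exist a roof
function $f\ge1$ and a minimal set $M\subset\Gamma\backslash G$ such that the
horocycle flow on $M$ is topologically conjugate to the special flow on $X_f$.
Every vector in $Y(M)$ has norm at least $1/2$.
\end{proposition}

\begin{proof}
{\bf Step~1: towers.}
Take compact open sets $\emptyset=K_0\subsetneq K_1\subsetneq\cdots$ with union $X$.
By an {\em $n$-block} we mean a maximal segment of consecutive points of an orbit
contained in $K_n$. The lengths of $n$-blocks are bounded, because otherwise $K_n$
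would contain a nonempty compact invariant set. The first points of $n$-blocks form
the compact open set $K_n\setminus SK_n$, on which the length is locally constant.
By induction on $n$, partition this set into finitely many nonempty clopen sets $B$
with the following properties:
\begin{enumerate}[(i)]
\item
the $n$-blocks starting in $B$ have a common length $h$;
\item
each {\em level} $S^iB$, $0\le i<h$, has diameter less than $1/n$, and is contained
either in $K_n\setminus K_{n-1}$ or in a level of stage $n-1$.
\end{enumerate}
We call $\{B,SB,\dots,S^{h-1}B\}$ an {\em $n$-column}. An $n$-block is a
concatenation of $(n-1)$-blocks and of single points of $K_n\setminus K_{n-1}$.
Write for each $(n-1)$-block its column, and for each single point a symbol
$\ell_n$. The resulting word is the same for all $n$-blocks in a given $n$-column.

Identify, inductively, the symbols $\ell_n$ and the columns with distinct vertices
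of $\D$. We require that $c(\ell_n)$ be empty and that the word of a column be the
word of its vertex. This is possible because every word occurs infinitely often.
Let $V\subset\N$ be the set of vertices thus used. If $e^+\in V$, then $e^-\in V$.
Each $j\in V$ is the lower end of only finitely many edges with upper end in $V$.
Hence, the set $Z_j$ of rays which start at $j$ and stay in $V$ is compact.

A point $x\in K_n\setminus K_{n-1}$ determines a ray in $Z_{\ell_n}$. Its first edge
records the position of $x$ in its $n$-block, its second edge records the position
of this block in the $(n+1)$-block, and so on. Conversely, a ray in $Z_{\ell_n}$
singles out a decreasing sequence of levels, whose intersection is one point. We
may therefore identify $X$ with the topological sum of the spaces $Z_{\ell_n}$. Two
points lie in one orbit if and only if they lie in a common $m$-block for some $m$.
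By (ii), this happens if and only if their rays share a tail.

{\bf Step~2: the roof function.}
Let $x\in X$, and let $m$ be the least integer with $x,Sx\in K_m$. Then, as rays,
\[
x=Qey\quad\textrm{and}\quad Sx=Q'e'y,
\]
where $y$ starts at the $m$-column $j$ containing $x$, the edges $e<e'$ have upper
end $j$, and $Q,Q'$ are finite upward paths, possibly empty. The data $Q,e,Q',e'$
are locally constant in $x$. Repeated use of Lemma~\ref{displacement} gives
\[
\Psi(x)=\Psi(y)u_{d(ey)+s}\quad\textrm{and}\quad\Psi(Sx)=\Psi(y)u_{d(e'y)+s'}.
\]
Here $s$ and $s'$ are the sums of the displacements along $Q$ and $Q'$. They depend
continuously on $x$, and lie between $0$ and
$\sum_{i<j}2\exp(t_i)\le4\exp(t_j/10)$. Put
\[
f(x)=d(e'y)+s'-d(ey)-s.
\]
Then $f$ is continuous, $\Psi(Sx)=\Psi(x)u_{f(x)}$, and
\[
f(x)\ge\exp(3t_j/4)-4\exp(t_j/10)\ge1.
\]
Consequently, $\Theta[x,s]=\Psi(x)u_s$ defines a continuous map
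$\Theta:X_f\to\Gamma\backslash G$ which intertwines the flows. The definition of
$\Psi$ shows the following.
\begin{enumerate}
\item[($*$)]
If $\Gamma g=\Theta[x,s]$, then $\varpi(g)=\xi(\omega)$ for an admissible path
$\omega$ which starts at $1$ and shares a tail with $x$.
\end{enumerate}

{\bf Step~3: $\Theta$ is injective.}
Suppose $\Theta[x,s]=\Theta[x',s']$. By ($*$) and
Proposition~\ref{key}~\eqref{key_injective}, the rays $x$ and $x'$ share a tail, so
they lie in one $S$-orbit. Thus, distinct orbits of $X_f$ have disjoint images. If
$\Theta$ were not injective on some orbit, then the image of this orbit would be
compact. Since the orbit is dense, its image would contain all of $\Theta(X_f)$.
This is impossible, because the uncountable space $X$ has more than one orbit.

{\bf Step~4: $\Theta$ is proper.}
Suppose $\{\Theta(p_k)\}_k$ converges, and choose a convergent sequence $\{g_k\}$ in
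$G$ with $\Gamma g_k=\Theta(p_k)$. Write $\varpi(g_k)=\xi(\omega_k)$ as in ($*$).
These vectors are bounded. By Proposition~\ref{key}~\eqref{key_proper}, we may pass
to a subsequence along which $\omega_k=Py_k$ with a fixed head $P$. Let $j$ be the
vertex at which $P$ ends. The ray $y_k$ eventually stays in $V$. Since $e^+\in V$
implies $e^-\in V$, we have $j\in V$ and $y_k\in Z_j$. Passing to a further
subsequence, we may assume that $\{y_k\}$ converges in $Z_j$. We have
\[
g_k=g_PF(\xi(y_k))u_{s_k}
\]
for some $s_k\in\R$, and $\{s_k\}$ converges because the other factors do. Choose an
upward path $Q$, possibly empty, from some $\ell_n$ to $j$. The points $x_k=Qy_k$
converge in $X$. By Lemma~\ref{displacement}, $\Psi(x_k)=\Psi(y_k)u_{d_k}$ for a
convergent sequence $\{d_k\}$. Therefore,
\[
\Theta(p_k)=\Psi(y_k)u_{s_k}=\Theta[x_k,s_k-d_k].
\]
By Step~3, $p_k=[x_k,s_k-d_k]$, and this sequence converges.

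It follows that $\Theta$ is a homeomorphism onto a closed set $M$, which is minimal
because the special flow is. The last assertion follows from ($*$) and
Proposition~\ref{key}~\eqref{key_proper}.
\end{proof}

The next lemma is proved by the usual ping-pong construction, with attention to the
norms.

\begin{lemma}\label{first_kind}
There exists a group $\Gamma'$ of the first kind with
$\Gamma\subset\Gamma'\subset\Gamma_0$ such that the covering map
$\Gamma\backslash G\to\Gamma'\backslash G$ sends every minimal set constructed in
Proposition~\ref{realization} homeomorphically onto a closed set.
\end{lemma}

\begin{proof}
Let $W$ be the union of the sets $Y(M)$, where $M$ runs over these minimal sets.
Let $I_1,I_2,\dots$ be a base of open intervals of $\PP$. We construct groups
$\Gamma=\Delta_0\subset\Delta_1\subset\cdots$ in $\Gamma_0$ such that the vectors in
$\Delta_kW$ have norms at least $1/2$ and directions in $\Lambda(\Delta_k)$. For
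$k=0$, this holds by Proposition~\ref{realization} and Lemma~\ref{dichotomy}.

Suppose $\Delta=\Delta_{k-1}$ has been defined. If $I_k$ meets $\Lambda(\Delta)$, put
$\Delta_k=\Delta$. Otherwise, choose a nondegenerate closed interval $J\subset I_k$
such that $gJ\cap J=\emptyset$ for all $g\in\Delta\setminus\{1\}$. This is possible
because $\Delta$ acts freely and properly discontinuously outside its limit set.
Take $c_J$ from Lemma~\ref{ordinary}, applied to $\Delta$, and fix $L>1$ with
$c_JL\ge2k$. By (\ref{fact_limit}), $\Gamma_0$ contains a hyperbolic element with
both fixed points in the interior of $J$. A high power $\gamma$ of this element has
the following property: if the direction of $z$ is not in $J$ and $m\ne0$, then the
direction of $\gamma^mz$ is in $J$ and $\|\gamma^mz\|\ge L^{|m|}\|z\|$. Let
$\Delta_k$ be the group generated by $\Delta$ and $\gamma$.

Every element of $\Delta_k\setminus\Delta$ has the form $wh$, where $h\in\Delta$ and
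\[
w=h_1\gamma^{m_1}h_2\gamma^{m_2}\cdots h_n\gamma^{m_n}
\]
with $n\ge1$, $m_i\ne0$, $h_i\in\Delta$, and $h_i\ne1$ for $i\ge2$. Let
$z\in\Delta W$. Applying the letters of $w$ one by one, we see that the direction of
$wz$ lies in $h_1J$, and that
\[
\|wz\|\ge\frac12\prod_{i=1}^nc_J\|h_i\|L^{|m_i|}\ge k.
\]
In particular, the inductive hypothesis is preserved. Moreover, $w\Delta W$ is
disjoint from $\Delta W$, since $h_1J$ misses $\Lambda(\Delta)$. The same inequality
shows that only finitely many of the sets $w\Delta W$ meet a given bounded set.

Put $\Gamma'=\bigcup_k\Delta_k$. Its limit set meets every $I_k$, so it is of the
first kind. Let $Y=Y(M)$ for one of our minimal sets. By induction on $k$, the set
$\Delta_kY\setminus\Delta_{k-1}Y$ is a locally finite union of closed sets, and it
consists of vectors of norm at least $k$. Hence, both $\Gamma'Y$ and
$\Gamma'Y\setminus Y$ are closed. Also, $gY\cap Y=\emptyset$ for every
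$g\in\Gamma'\setminus\Gamma$. These three facts say, respectively, that the image of
$M$ is closed, that the covering map from $M$ onto this image is open, and that it
is injective on $M$.
\end{proof}

\begin{theorem}\label{main}
Every oriented hyperbolic surface of finite area has a covering surface $\Sigma$ of
the first kind with the following property. For every locally compact Cantor minimal
system $(X,S)$, the horocycle flow of $\Sigma$ has a minimal set on which it is
topologically conjugate to a special flow over $(X,S)$.

Hence, up to continuous time change, the minimal sets of horocycle flows on
hyperbolic surfaces are exactly the closed orbits, the non-wandering sets of
non-elementary convex cocompact surfaces, and the special flows over locally compact
Cantor minimal systems.
\end{theorem}

\begin{proof}
Let $\Gamma_0$ be the lattice of the given surface, and put
$\Sigma=\Gamma'\backslash{\mathbb H}^2$. The first assertion follows from
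Proposition~\ref{realization} and Lemma~\ref{first_kind}. The second follows from the
first, Theorem~\ref{trichotomy} and (\ref{fact_minimal}).
\end{proof}

\begin{corollary}\label{measures}
Let $\Sigma$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item\label{cor_ergodic}
Let $T$ be an ergodic, invertible, measure-preserving transformation of a
non-atomic Lebesgue space of finite or $\sigma$-finite infinite measure. Then, the
horocycle flow of $\Sigma$ has a minimal set $M$ which carries a unique, up to
scaling, invariant Radon measure, and with respect to this measure the flow on $M$
is isomorphic to a special flow over $T$.
\item\label{cor_simplex}
Let $\mathcal K$ be a nonempty metrizable Choquet simplex. Then, the horocycle flow
of $\Sigma$ has a minimal set $M$ whose cone of invariant Radon measures is affinely
isomorphic to the cone over $\mathcal K$.
\end{enumerate}
In both cases, every invariant Radon measure on $M$ is singular to each of its
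nontrivial translates under the geodesic flow.
\end{corollary}

\begin{proof}
The invariant Radon measures of a special flow on $X_f$ are exactly the measures
which are locally the product of Lebesgue measure and an $S$-invariant Radon measure
on $X$. By Theorem~\ref{main}, it is therefore enough to find suitable systems
$(X,S)$. The last assertion then follows from Theorem~\ref{trichotomy}.

Suppose first that $T$ preserves an infinite measure. By \cite{Y}, $T$ is isomorphic
to a locally compact Cantor minimal system equipped with its unique, up to scaling,
invariant Radon measure. This proves \eqref{cor_ergodic} in this case.

If $T$ preserves a finite measure, then it is isomorphic to a uniquely ergodic
minimal homeomorphism of a compact Cantor set \cite{J,Kr}. Likewise, $\mathcal K$ is
the simplex of invariant probability measures of some minimal homeomorphism of a
compact Cantor set \cite{Do}. Let $(C,R)$ denote either of these systems. Choose
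clopen sets $C=U_0=U_1\supset U_2\supset\cdots$ whose intersection is one point
$y_0$. On $X=\bigsqcup_{k\in\Z}U_{|k|}\times\{k\}$, define a homeomorphism by
\[
S(y,k)=
\begin{cases}
(Ry,0)&\textrm{if }k=-1,\\
(y,-k)&\textrm{if }k\ge1\textrm{ and }y\notin U_{k+1},\\
(y,k+1)&\textrm{otherwise}.
\end{cases}
\]
The first return map to $C\times\{0\}$ is defined except at $y_0$, and coincides
with $R$. Every $S$-orbit meets $C\times\{0\}$ in a set containing a forward or a
backward $R$-orbit. Hence, $(X,S)$ is a locally compact Cantor minimal system, and
its invariant Radon measures have no atoms. It follows that restriction to
$C\times\{0\}$ is an affine bijection from these measures onto the finite
$R$-invariant measures, with inverse
$\nu\mapsto\sum_k\nu|_{U_{|k|}}\times\delta_k$. Off a null set, a special flow over
$(X,S)$ is a special flow over $(C,R)$. This completes the proof.
\end{proof}

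\begin{thebibliography}{99}

\bibitem{AM}
J.~M. Aarts and M.~Martens, \emph{Flows on one-dimensional spaces}, Fund. Math.
\textbf{131} (1988), 53--67.

\bibitem{B}
M.~Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J.
\textbf{61} (1990), 779--803.

\bibitem{D1}
F.~Dal'Bo, \emph{Remarques sur le spectre des longueurs d'une surface et comptages},
Bol. Soc. Brasil. Mat. \textbf{30} (1999), 199--221.

\bibitem{D2}
F.~Dal'Bo, \emph{Geodesic and horocyclic trajectories}, Universitext, Springer,
London, 2011.

\bibitem{DFLM}
F.~Dal'Bo, J.~Farre, O.~Landesberg and Y.~Minsky, \emph{Weaving geodesics and new
phenomena in horocyclic dynamics}, arXiv:2510.24609.

\bibitem{Da}
A.~I. Danilenko, \emph{Strong orbit equivalence of locally compact Cantor minimal
systems}, Internat. J. Math. \textbf{12} (2001), 113--123.

\bibitem{Do}
T.~Downarowicz, \emph{The Choquet simplex of invariant measures for minimal flows},
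Israel J. Math. \textbf{74} (1991), 241--256.

\bibitem{E}
P.~Eberlein, \emph{Horocycle flows on certain surfaces without conjugate points},
Trans. Amer. Math. Soc. \textbf{233} (1977), 1--36.

\bibitem{FLM}
J.~Farre, O.~Landesberg and Y.~Minsky, \emph{Classification of horocycle orbit
closures in $\Z$-covers}, preprint, 2024.

\bibitem{Fu}
H.~Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Recent advances
in topological dynamics, Lecture Notes in Math., vol. 318, Springer, 1973,
pp.~95--115.

\bibitem{H1}
G.~A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J.
\textbf{2} (1936), 530--542.

\bibitem{H2}
G.~A. Hedlund, \emph{Fuchsian groups and mixtures}, Ann. of Math. \textbf{40}
(1939), 370--383.

\bibitem{J}
R.~I. Jewett, \emph{The prevalence of uniquely ergodic systems}, J. Math. Mech.
\textbf{19} (1969/70), 717--729.

\bibitem{KM}
J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed
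hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

\bibitem{Kr}
W.~Krieger, \emph{On unique ergodicity}, Proceedings of the Sixth Berkeley Symposium
on Mathematical Statistics and Probability, vol.~II, Univ. California Press, 1972,
pp.~327--346.

\bibitem{Ku}
M.~Kulikov, \emph{The horocycle flow without minimal sets}, C. R. Math. Acad. Sci.
Paris \textbf{338} (2004), 477--480.

\bibitem{LL}
O.~Landesberg and E.~Lindenstrauss, \emph{On Radon measures invariant under
horospherical flows on geometrically infinite quotients}, Int. Math. Res. Not.
(2022), no.~15.

\bibitem{Mats}
S.~Matsumoto, \emph{Horocycle flows without minimal sets}, J. Math. Sci. Univ. Tokyo
\textbf{23} (2016), 661--673.

\bibitem{Matu}
H.~Matui, \emph{Topological orbit equivalence of locally compact Cantor minimal
systems}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1871--1903.

\bibitem{R}
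M.~Ratner, \emph{Raghunathan's conjectures for $\mathrm{SL}(2,\R)$}, Israel J. Math.
\textbf{80} (1992), 1--31.

\bibitem{S}
O.~Sarig, \emph{The horocyclic flow and the Laplacian on hyperbolic surfaces of
infinite genus}, Geom. Funct. Anal. \textbf{19} (2010), 1757--1812.

\bibitem{Y}
H.~Yuasa, \emph{Uniform sets for infinite measure-preserving systems}, J. Anal. Math.
\textbf{120} (2013), 333--356.

\end{thebibliography}

\end{document}
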